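# The best constant in the noncommutative Doob inequality, and sharp Φ-moment maximal inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the noncommutative Doob maximal inequality in $L_p$, $1<p<2$, is $1/\cos^2(\pi/2p)$. Equivalently, the best constant in the dual Doob inequality in $L_q$, $q>2$, is $1/\sin^2(\pi/2q)$. This proves a conjecture of Sukochev and Zhou in a stronger form. We deduce the Φ-moment Doob inequality of Bekjan, Chen and Osękowski with explicit constants and without the $\Delta_2$-condition. For a class of Orlicz functions containing $t^p$ and $t^p\log(1+t)$, we obtain its exact constant.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal faithful tracial state $\tau$. Let $(\mathcal M_n)_{n\ge1}$ be an increasing sequence of von Neumann subalgebras, with trace preserving conditional expectations $\mathcal E_n$. Throughout, $1<p<\infty$ and $q=p/(p-1)$.

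An Orlicz function is a convex, strictly increasing function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. Following [BCO], put
$$\tau\big[\Phi({\sup_n}^+x_n)\big]=\inf\ \tfrac12\big(\tau\Phi(|a|^2)+\tau\Phi(|b|^2)\big)\sup_n\|y_n\|,$$
where the infimum runs over all factorizations $x_n=ay_nb$ with $\|y_n\|\le1$. The norm $\|\sup_n^+x_n\|_p$ is the infimum of $\|a\|_{2p}\|b\|_{2p}$ over the same factorizations.

### Previous results

Junge [J] proved that $\|\sup^+_n\mathcal E_nx\|_p\le C_p\|x\|_p$. Junge and Xu [JX1, JX2] showed that the optimal order of $C_p$ as $p\to1$ is $(p-1)^{-2}$.

Bekjan, Chen and Osękowski [BCO, Theorem 4.1] proved
$$\tau\big[\Phi({\sup_n}^+\mathcal E_nx)\big]\le C_\Phi\,\tau\Phi(|x|)\tag{1.1}$$
with an unspecified constant, when the indices of $\Phi$ satisfy $1<p_\Phi\le q_\Phi<\infty$. Their interpolation theorem was extended and refined by Dirksen [D] and by Cadilhac and Ricard [CR]. Jiao, Sukochev, Wu and Zanin [JSWZ] proved a distributional dual Doob inequality. These methods reach the optimal order of growth, but do not identify the best constants.

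Sukochev and Zhou [SZ] proved that for $p\ge2$ the best constant in $L_p$ is the classical one, $q$. For $1<p<2$, they conjectured that the dual inequality holds with constant $q^2$. To my knowledge, the best constant was not known for any $p$ in this range.

Recently Long [L] computed the norm of the triangular truncation on the Schatten class $S_r$ to be $1/\sin(\pi/r)$. This is the case of (1.3) below for one particular filtration and a special class of sequences (see Section 6). We do not use Long's theorem.

### New results

Put
$$d_p=\begin{cases}\dfrac1{\cos^2(\pi/2p)}=\dfrac1{\sin^2(\pi/2q)},&1<p\le2,\\[3mm] q,&2\le p<\infty.\end{cases}$$

**Theorem 1.** *Let $1<p<\infty$.*

(a) *For every finite sequence of positive elements $a_n\in L_q(\mathcal M)$,*
$$\Big\|\sum_n\mathcal E_na_n\Big\|_q\le d_p\Big\|\sum_na_n\Big\|_q .$$

(b) *For every positive $x\in L_p(\mathcal M)$ there is a positive $a\in L_p(\mathcal M)$ with $\mathcal E_nx\le a$ for all $n$ and $\|a\|_p\le d_p\|x\|_p$. For every $x\in L_p(\mathcal M)$,*
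$$\|{\sup_n}^+\mathcal E_nx\|_p\le d_p\|x\|_p.$$

*The constant $d_p$ is best possible in (a) and (b), already for finite-dimensional algebras.*

The new range is $1<p<2$. Since $\sin(\pi/2q)>1/q$, the conjecture of [SZ] follows. As $p\to1$ we have $d_p\sim4\pi^{-2}(p-1)^{-2}$.

**Theorem 2.** *Let $\Phi$ be an Orlicz function, let $1<p<\infty$, and suppose $\tau\Phi(|x|)<\infty$.*

(a) *If $s\mapsto\Phi^{-1}(s^p)$ is operator monotone, then*
$$\tau\big[\Phi({\sup_n}^+\mathcal E_nx)\big]\le d_p^{\,p}\ \tau\Phi(|x|).\tag{1.2}$$
*If also $\Phi(\lambda t)/\Phi(\lambda)\to t^p$ as $\lambda\to\infty$ for each $t>0$, then $d_p^{\,p}$ is the best constant for this particular $\Phi$. Both hypotheses hold for $t^p$ and for $t^p\log(1+t^\beta)$, $0<\beta\le1$.*

(b) *If $\Phi^{1/p}$ is convex, then*
$$\tau\big[\Phi({\sup_n}^+\mathcal E_nx/\mu)\big]\le d_p^{\,p}\ \tau\Phi(|x|)$$
*with $\mu=2$. If $\Phi(\lambda t)\le(\kappa\lambda)^p\Phi(t)$ for all $t>0$ and $0<\lambda\le1$, the same holds with $\mu=2(1+\kappa)$.*

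The last hypothesis holds for some $\kappa$ whenever $1<p<p_\Phi$. Thus (b) needs no condition on $q_\Phi$, and it gives (1.1) when $q_\Phi<\infty$. We do not claim that the factors $\mu$ are optimal.

We also obtain the best constant in the noncommutative Stein inequality outside the range $4/3<r<4$.

**Corollary 3.** *If $1<r\le4/3$ or $4\le r<\infty$, then for finite sequences in $L_r(\mathcal M)$,*
$$\Big\|\Big(\sum|\mathcal E_nz_n|^2\Big)^{1/2}\Big\|_r\le\frac1{\sin(\pi/r)}\Big\|\Big(\sum|z_n|^2\Big)^{1/2}\Big\|_r,\tag{1.3}$$
*and the constant is best possible.*

### Method

Put $A_n=\sum_{j\le n}\mathcal E_ja_j$. If $b_n\in\mathcal M_n$ and $0\le b_1\le\dots\le b_N$, then
$$\sum_n\tau\big(b_n(A_n-A_{n-1})\big)=\sum_n\tau(b_na_n)\le\tau\Big(b_N\sum_na_n\Big).\tag{1.4}$$
The classical argument, also used in [SZ], takes $b_n=A_n^{q-1}$ and telescopes $\tau(A_n^q)$. For $q>2$ this sequence need not increase.

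We instead construct an increasing sequence $b_n$ from a concave maximization problem, and telescope its value $U(A_n,b_n)$. The problem is built from logarithmic determinants, a tool that goes back to Matsaev and Gohberg–Krein in the study of triangular truncation and is also used in [L]. The main step is a lower bound for $U(A,b)$. We prove it by minimizing over the unitary orbit of $b$ and showing that the problem becomes commutative at a minimum.

In Sections 2–5 all operators are bounded, and $X>0$ means that $X$ is positive and invertible. States are not assumed to be normal.

## 2. Quadratic pencils

Call a pair $(R,S)$ of self-adjoint elements of $\mathcal M$ *admissible* if
$$P(t)=t^2+tS+R>0\qquad\text{for all }t\ge0.$$
The admissible pairs form a convex, norm open set. Locally uniformly on this set, $P(t)\ge c(1+t^2)$ for some $c>0$. This justifies the convergence of the integrals below and differentiation under the integral sign. For $t>0$ put
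$$w(t)=t^2P(t)^{-1}=(1+S/t+R/t^2)^{-1}.$$

We use the companion matrix $C$ and the auxiliary matrices
$$C=\begin{pmatrix}0&1\\-R&S\end{pmatrix},\quad e=\begin{pmatrix}1\\0\end{pmatrix},\quad f=\begin{pmatrix}0\\1\end{pmatrix},\quad H=(f,\ Cf)=\begin{pmatrix}0&1\\1&S\end{pmatrix}.$$
For complex $t$, the matrix $t+C$ is invertible if and only if $P(t)$ is, and then
$$(t+C)^{-1}f=\begin{pmatrix}-P(t)^{-1}\\ tP(t)^{-1}\end{pmatrix}.\tag{2.1}$$
So the spectrum of $C$ avoids $(-\infty,0]$. Using principal powers, define
$$\omega_\nu=\omega_\nu(R,S)=e^*C^\nu f\in\mathcal M\qquad(\nu\in\mathbb R).$$

We have $CH=HC^*$ and $He=f$. Hence $e^*h(C)f=e^*h(C)He$ is self-adjoint whenever $h$ is holomorphic near the spectrum and $h(\bar z)=\overline{h(z)}$. In particular every $\omega_\nu$ is self-adjoint. From $e^*C=f^*$ and $f^*C=-Re^*+Sf^*$ we get
$$\omega_0=0,\qquad\omega_1=1,\qquad\omega_{\nu+2}=S\omega_{\nu+1}-R\omega_\nu .\tag{2.2}$$

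For $0<\alpha<1$ let $dm_\alpha=\pi^{-1}\sin(\pi\alpha)\,t^\alpha dt$ on $(0,\infty)$. The standard formulas
$$C^\alpha=\int\big(t^{-1}-(t+C)^{-1}\big)dm_\alpha,\qquad C^{-\alpha}=\int(t+C)^{-1}t^{-2\alpha}dm_\alpha$$
and (2.1) give $-\omega_{-\alpha}>0$ and
$$\omega_\alpha=\int P^{-1}dm_\alpha>0,\quad \omega_{\alpha+1}=\int\frac{1-w}{t}\,dm_\alpha,\quad \omega_{\alpha+2}=\int\Big(w-1+\frac St\Big)dm_\alpha .\tag{2.3}$$
Define
$$\Lambda_\alpha(R,S)=\int\tau\Big[\log\Big(1+\frac St+\frac R{t^2}\Big)-\frac St\Big]dm_\alpha(t).$$

**Lemma 2.1.** *Let $0<\alpha<1$.*

(a) *$\Lambda_\alpha$ is strictly concave. Its derivative in the direction $(R',S')$ is $\tau(\omega_\alpha R')-\tau(\omega_{\alpha+1}S')$.*

(b) *The map $(R,S)\mapsto(\omega_\alpha,\omega_{\alpha+1})$ is injective on admissible pairs.*

(c) *$\omega_{\alpha+2}\le\omega_{\alpha+1}\omega_\alpha^{-1}\omega_{\alpha+1}$.*

*Proof.* The first derivative is $\int\tau[P^{-1}(R'+tS')-S'/t]\,dm_\alpha$, which has the stated form by (2.3). The second derivative is
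$$-\int\|P^{-1/2}(R'+tS')P^{-1/2}\|_2^2\,dm_\alpha,$$
which is negative unless $R'=S'=0$. This proves (a). Part (b) follows because the gradient of a strictly concave function is injective.

For (c), note that
$$C^\alpha H=\begin{pmatrix}\omega_\alpha&\omega_{\alpha+1}\\ \omega_{\alpha+1}&\omega_{\alpha+2}\end{pmatrix},\qquad H^{-1}=\begin{pmatrix}-S&1\\1&0\end{pmatrix}.$$
The column $\xi=H^{-1}C^{-\alpha}f$ has second entry $\omega_{-\alpha}$ and satisfies $C^\alpha H\xi=f$. Eliminating its first entry gives
$$(\omega_{\alpha+2}-\omega_{\alpha+1}\omega_\alpha^{-1}\omega_{\alpha+1})\,\omega_{-\alpha}=1 .$$
Since $-\omega_{-\alpha}>0$, (c) follows. ∎

**From now until the end of Section 5, fix $1<p<2$.** Write
$$m=m_{p-1},\quad\Lambda=\Lambda_{p-1},\quad\theta=\frac\pi{2q},\quad\gamma=-\cos\frac\pi p\in(0,1),\quad k=\frac1{1-\gamma}.$$

Let $(r,s)$ be a scalar admissible pair, and let $z_1,z_2$ be the roots of $z^2-sz+r$. Then
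$$\omega_\nu(r,s)=\frac{z_1^\nu-z_2^\nu}{z_1-z_2},\qquad\Lambda(r,s)=-\frac{z_1^p+z_2^p}p,\tag{2.4}$$
with the usual interpretation if $z_1=z_2$. The second formula comes from $\int[\log(1+z/t)-z/t]\,dm=-z^p/p$, which is checked by differentiating in $z$.

For a state $\varphi$, the scalar pair $(\varphi(R),\varphi(S))$ is admissible and $\varphi(P^{-1})\ge\varphi(P)^{-1}$. By (2.3),
$$\varphi(\omega_p(R,S))\le\omega_p(\varphi(R),\varphi(S)).\tag{2.5}$$

**Lemma 2.2.** *If $(R,S)$ is admissible and $\omega_p>0$, then $P(t)\ge(1-\gamma)(t^2+R)$ and $w(t)\le k$ for $t>0$. Moreover the spectrum of $C$ lies in the sector $\{z\neq0:|\arg z|<\pi/p\}$.*

*Proof.* Let $\varphi$ be a state and put $r=\varphi(R)$, $s=\varphi(S)$. If the roots $z_1,z_2$ are real, they are positive. Otherwise they equal $\sqrt r\,e^{\pm i\vartheta}$ with $0<\vartheta<\pi$. In that case (2.4) and (2.5) give $\sin p\vartheta>0$, so $\vartheta<\pi/p$.

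In both cases $s\ge-2\gamma\sqrt r$, and hence $ts\ge-\gamma(t^2+r)$. As $\varphi$ is arbitrary, the two inequalities follow.

If $z$ is in the spectrum of $C$, then $P(-z)$ is not invertible. So $\varphi(P(-z))=0$ for some state $\varphi$, and $z$ is one of the corresponding roots. ∎

## 3. The potential

For $A,b>0$ in $\mathcal M$ put $D=A^{1/2}b^{-1}A^{1/2}$ and define
$$J_{A,b}(R,S)=\tau(AS)-\tau(DR)+\Lambda(R,S),\qquad U(A,b)=\sup J_{A,b}.$$
The supremum is over all admissible pairs. We say that an admissible pair $(R,S)$ *represents* $(A,b)$ if
$$\omega_p=A,\qquad\omega_{p-1}=D.$$
In that case $(R,S)$ maximizes $J_{A,b}$, by Lemma 2.1(a). Substituting (2.3) and using $w(S/t+R/t^2)=1-w$, we obtain
$$U(A,b)=J_{A,b}(R,S)=\int\tau(w-1-\log w)\,dm\ \ge0 .\tag{3.1}$$

Not every pair $(A,b)$ is represented, so we add a barrier. For $0<\varepsilon\le1$ let
$$J^\varepsilon_{A,b}(R,S)=J_{A,b}(R,S)+\varepsilon\,\tau(\log R),\qquad U^\varepsilon(A,b)=\sup J^\varepsilon_{A,b}.$$

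**Lemma 3.1.** *The function $J^\varepsilon_{A,b}$ has a unique admissible maximizer. It is characterized by*
$$\omega_p=A,\qquad\omega_{p-1}+\varepsilon R^{-1}=D,\tag{3.2}$$
*and its entries lie in the von Neumann algebra generated by $A$ and $b$.*

*If $c^{-1}\le A,D\le c$, the maximizer belongs to*
$$\mathcal K=\{(R,S):\ r_0\le R\le K,\ \ S\le L,\ \ tS\ge-\gamma(t^2+R)\text{ for all }t>0\},$$
*where $r_0=\varepsilon/(2c)$, and $K,L\ge1$ depend only on $c$ and $p$.*

*Proof.* The constants $K$ and $L$ will be chosen below, in that order. A pair belongs to $\mathcal K$ if and only if, for every state $\varphi$, the numbers $r=\varphi(R)$ and $s=\varphi(S)$ satisfy
$$r-r_0\ge0,\qquad K-r\ge0,\qquad L-s\ge0,\qquad s+2\gamma\sqrt r\ge0 .\tag{3.3}$$
The set $\mathcal K$ is nonempty, convex, bounded in operator norm, and weakly compact in $L_2\times L_2$. On $\mathcal K$ we have $P(t)\ge(1-\gamma)(t^2+R)$. So its elements are admissible, and the gradient of $J^\varepsilon_{A,b}$,
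$$G_1=\omega_{p-1}+\varepsilon R^{-1}-D,\qquad G_2=A-\omega_p,$$
is bounded on $\mathcal K$. Hence $J^\varepsilon_{A,b}$ is $L_2$-continuous on $\mathcal K$. Being concave, it is weakly upper semicontinuous there. Let $(R,S)$ maximize it over $\mathcal K$.

We examine each way in which a state $\varphi$ can give equality in (3.3).

*Case $r=r_0$.* Then $\varphi(G_1)\ge\varepsilon/r_0-c>0$.

*Case $r=K$.* We have $\omega_{p-1}\le k\int(t^2+R)^{-1}dm=c_pR^{p/2-1}$, with $c_p$ depending only on $p$. Since $R\le K$ and $\varphi(R)=K$, the state $\varphi$ acts on continuous functions of $R$ as evaluation at $K$. Hence
$$\varphi(G_1)\le c_pK^{p/2-1}+K^{-1}-c^{-1}.$$
Choose $K$ so large that the right side is negative.

*Case $s=L$.* We have $S\ge-2\sqrt K$. For $t\ge t_0:=3\sqrt K$ it follows that $P(t)\ge t(t+S)>0$, so $w\le t(t+S)^{-1}$. As in the previous case, this gives $\varphi(1-w)\ge L/(t+L)$. For all $t$ we have $w\le k$. Therefore
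$$\varphi(\omega_p)\ge\int_{t_0}^\infty\frac L{t+L}\frac{dm}t-k\int_0^{t_0}\frac{dm}t .$$
The right side tends to infinity with $L$. Choose $L$ so that it exceeds $c$. Then $\varphi(G_2)<0$.

*Case $s=-2\gamma\sqrt r$.* The roots are $\sqrt r\,e^{\pm i\pi/p}$, so $\omega_p(r,s)=0$. By (2.5), $\varphi(G_2)\ge c^{-1}$. Also $\varphi(G_1)\ge-c$.

Put $\rho=\sqrt{r_0}/(2c^2)$ and consider the path $(R+h\rho G_1,\ S+hG_2)$. Whenever one of the four functions in (3.3) vanishes at a state for $h=0$, its $h$-derivative there is strictly positive. For the fourth function, this derivative is
$$\varphi(G_2)+\gamma\rho\,\varphi(G_1)/\sqrt r\ge1/(2c).$$
The four functions and their $h$-derivatives are jointly continuous in $(\varphi,h)$ for small $h$. By compactness of the state space, the path stays in $\mathcal K$ for small $h\ge0$.

Maximality now gives $\rho\|G_1\|_2^2+\|G_2\|_2^2\le0$, which is (3.2). By strict concavity, a solution of (3.2) is the unique maximizer among all admissible pairs. Finally, the construction can be carried out in the von Neumann algebra generated by $A$ and $b$. ∎

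Let $(R,S)$ be this maximizer and put $\widehat R=A^{1/2}RA^{1/2}$. Define $b'$ by
$$b'^{-1}=A^{-1/2}\omega_{p-1}A^{-1/2}=b^{-1}-\varepsilon\widehat R^{-1}.\tag{3.4}$$
Then $(R,S)$ represents $(A,b')$, and
$$b'\ge b,\qquad U(A,b')=J_{A,b}(R,S)+\varepsilon .\tag{3.5}$$

## 4. Increasing $A$

**Proposition 4.1.** *Let $0<\delta\le1/(2k)$ and $0<\varepsilon\le1$. Let $A,A',b>0$ satisfy $A\le A'\le(1+\delta)A$. Then there is $b'\ge b$, in the von Neumann algebra generated by $A'$ and $b$, such that $(A',b')$ is represented and*
$$(1-2k^2\delta^2)\,U(A',b')\le U(A,b)+(1+\delta)\,\tau\big(b'(A'-A)\big)+\varepsilon .$$

*Proof.* Apply Lemma 3.1 and (3.4) to $(A',b)$. We obtain $b'\ge b$ and a pair $(R,S)$ representing $(A',b')$, with $J_{A',b}(R,S)=U(A',b')-\varepsilon$. Put
$$T=A'^{1/2}A^{-1/2},\qquad G=TT^*-1,\qquad X=X(t)=S/t+R/t^2 .$$
Then $0\le G\le\delta$. By Lemma 2.2, $X\ge-\gamma$ and $\|1-w\|\le k$. Thus $1+T^*XT\ge1-\gamma(1+\delta)>0$, and the pair $(T^*RT,T^*ST)$ is admissible.

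The linear terms of $J_{A,b}(T^*RT,T^*ST)$ equal those of $J_{A',b}(R,S)$. Hence
$$U(A,b)\ge U(A',b')-\varepsilon+\Lambda(T^*RT,T^*ST)-\Lambda(R,S).\tag{4.1}$$

The operator $1+T^*XT$ is similar to $1+XTT^*=(1+X)\big(1+(1-w)G\big)$. Put $Z=G^{1/2}(1-w)G^{1/2}$. Both $Z$ and $(1-w)G$ have norm at most $1/2$, and their powers have the same traces. Multiplicativity of the Fuglede–Kadison determinant [FK] therefore gives
$$\tau\log(1+T^*XT)-\tau\log(1+X)=\tau\log(1+Z).$$
Since $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, the right side is at least $\tau(G(1-w))-\delta^2\|1-w\|_2^2$. Also $\tau(T^*ST)-\tau(S)=\tau(GS)$. Integrating and using (2.3), we get
$$\Lambda(T^*RT,T^*ST)-\Lambda(R,S)\ge-\tau(G\omega_{p+1})-\delta^2\int\|1-w\|_2^2\,dm .\tag{4.2}$$

For $0<u\le k$, Taylor's formula gives $(1-u)^2\le2k^2(u-1-\log u)$. So by (3.1) the integral in (4.2) is at most $2k^2U(A',b')$.

Lemma 2.1(c) gives $\omega_{p+1}\le\omega_p\omega_{p-1}^{-1}\omega_p=A'^{1/2}b'A'^{1/2}$. With $\Delta=A'-A$ we have
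$$A'^{1/2}GA'^{1/2}=A'A^{-1}A'-A'=\Delta+\Delta A^{-1}\Delta\le(1+\delta)\Delta .$$
Hence $\tau(G\omega_{p+1})\le(1+\delta)\tau(b'\Delta)$. Inserting these two bounds into (4.2) and (4.1) proves the proposition. ∎

## 5. The lower bound for the potential

For positive $A,b$ define
$$Y(A,b)=\tan\theta\,\Big(\frac1q\,\tau\big((A\cos\theta)^q\big)+\frac1p\,\tau\big((b\sin\theta)^p\big)\Big).$$
This function is nondecreasing in each variable. We shall prove that $U\ge Y$, beginning with scalars.

**Lemma 5.1.** *If a scalar pair $(r,s)$ represents positive numbers $(A,b)$, then $J_{A,b}(r,s)\ge Y(A,b)$.*

*Proof.* Let $\sigma_\nu(u)=\sin(\nu\sqrt u)/\sqrt u$, an entire function of $u$. By Lemma 2.2, the roots $z_1,z_2$ can be written as $\rho e^{\pm i\sqrt u}$ with $\rho>0$ and $-\infty<u<\pi^2/p^2$. Put $x=s-r/b$, so that $Ax=\omega_{p+1}$ by (2.2). From (2.4),
$$A=\rho^{p-1}\frac{\sigma_p}{\sigma_1},\qquad b=\rho\frac{\sigma_p}{\sigma_{p-1}},\qquad x=\rho\frac{\sigma_{p+1}}{\sigma_p}.$$

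Fix $b$ and let $u$ range over $(-\infty,\pi^2/p^2)$, with $\rho=b\sigma_{p-1}/\sigma_p$. Then $(r(u),s(u))$ represents $(A(u),b)$, and
$$A=b^{p-1}\,\frac{\sigma_{p-1}^{\,p-1}\sigma_p^{\,2-p}}{\sigma_1},\qquad\frac x{A^{q-1}}=\frac{\sigma_{p+1}\sigma_1^{\,q-1}}{\sigma_p^{\,q}}.\tag{5.1}$$

For fixed real $u$, the function
$$\nu\mapsto\partial_u\log\sigma_\nu(u)=\frac{\nu\sqrt u\cot(\nu\sqrt u)-1}{2u}$$
is concave on $\{\nu>0:\nu^2u<\pi^2\}$. For $u>0$ this holds because $v\cot v$ is concave on $(0,\pi)$. For $u<0$ it holds because $v\coth v$ is convex. For $u=0$ the function is $-\nu^2/6$.

Apply this concavity to the convex combinations
$$1=(p-1)\cdot(p-1)+(2-p)\cdot p,\qquad p=\tfrac1q\cdot(p+1)+\tfrac{q-1}q\cdot1 .$$
By (5.1), $A$ is nonincreasing in $u$, and $x/A^{q-1}$ is nonincreasing for $u<\pi^2/(p+1)^2$. For the remaining values of $u$ we have $\sigma_{p+1}\le0$, so $x\le0$.

Let $u_0=(\pi/2p)^2$, which is less than $\pi^2/(p+1)^2$. Since $\pi/2p=\pi/2-\theta$, at $u_0$ we have
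$$A\cos\theta=\rho^{p-1},\qquad b\sin\theta=\rho,\qquad x=\rho\sin\theta,\qquad\Lambda=0 .$$
So at $u_0$ both $J=Ax+\Lambda$ and $Y$ equal $\rho^p\tan\theta$. Also $x=\lambda_0A^{q-1}$ there, where $\lambda_0=\sin\theta\cos^{q-1}\theta$.

The partial derivatives of $J_{A,b}(r,s)$ in $r$ and $s$ vanish along our curve. Therefore
$$\frac d{du}(J-Y)=(x-\lambda_0A^{q-1})\,\frac{dA}{du}.$$
This is nonpositive for $u<u_0$ and nonnegative for $u>u_0$. Hence $J\ge Y$ along the whole curve. ∎

The next lemma is proved by passing to a second pencil, whose companion matrix is similar to $C^p$.

**Lemma 5.2.** *Let $(R,S)$ be admissible with $\omega_p>0$. If $\omega_p$ commutes with $\omega_{p+1}$, then $R$, $S$ and all the $\omega_\nu$ lie in one abelian von Neumann subalgebra.*

*Proof.* Put $A=\omega_p$. Let $\mathcal A$ be a maximal abelian self-adjoint subalgebra of $\mathcal M$ containing $A$ and $\omega_{p+1}$. Put $B=C^p$. By Lemma 2.2, the spectrum of $B$ avoids $(-\infty,0]$, and $B^\nu=C^{p\nu}$ for real $\nu$.

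Set $\tilde e=eA^{-1/2}$ and $\tilde f=fA^{-1/2}$, so that $\tilde e^*\tilde f=0$ and $\tilde e^*B\tilde f=1$. The matrix
$$(\tilde f,\ B\tilde f)=\begin{pmatrix}0&A\\1&\omega_{p+1}\end{pmatrix}\begin{pmatrix}A^{-1/2}&0\\0&A^{-1/2}\end{pmatrix}$$
is invertible. So there are $\tilde R,\tilde S\in\mathcal M$ with $B^2\tilde f=B\tilde f\tilde S-\tilde f\tilde R$. For $Q(t)=t^2+t\tilde S+\tilde R$, this gives
$$(t+B)\big(\tilde f(t+\tilde S)-B\tilde f\big)=\tilde f\,Q(t).$$
Consequently, whenever $t+B$ is invertible,
$$\big(-\tilde e^*(t+B)^{-1}\tilde f\big)\,Q(t)=1 .\tag{5.2}$$

For $t\ge0$ the first factor in (5.2) is self-adjoint, by the remark preceding (2.2) with $h(z)=(t+z^p)^{-1}$. Since $Q(t)$ is invertible for large $t$, it follows that $\tilde R$ and $\tilde S$ are self-adjoint. Then (5.2) shows that $Q(t)$ is invertible for all $t\ge0$. It is positive for large $t$, hence for all $t\ge0$ by continuity. So $(\tilde R,\tilde S)$ is admissible.

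Let $\tilde C$ be its companion matrix. By (2.1) and (5.2),
$$e^*(z-\tilde C)^{-1}f=Q(-z)^{-1}=\tilde e^*(z-B)^{-1}\tilde f$$
outside the two spectra. Integrate against $z^\nu$ along a contour in $\mathbb C\setminus(-\infty,0]$ surrounding both spectra. This gives
$$\omega_\nu(\tilde R,\tilde S)=\tilde e^*B^\nu\tilde f=A^{-1/2}\,\omega_{p\nu}(R,S)\,A^{-1/2}.\tag{5.3}$$

For $\nu=1/p$ and $\nu=1+1/p$, the right side equals $A^{-1}$ and $A^{-1/2}\omega_{p+1}A^{-1/2}$, respectively. Both lie in $\mathcal A$. Lemma 2.1(b), now with $\alpha=1/p$, shows that $(v\tilde Rv^*,v\tilde Sv^*)=(\tilde R,\tilde S)$ for every unitary $v\in\mathcal A$. By maximality, $\tilde R,\tilde S\in\mathcal A$.

By (5.3), every $\omega_\nu(R,S)$ lies in $\mathcal A$. Finally, $S=\omega_2$ and $R=S^2-\omega_3$ by (2.2). ∎

**Proposition 5.3.** *$U(A,b)\ge Y(A,b)$ for all $A,b>0$.*

*Proof.* Choose $c$ with $c^{-1/2}\le A,b\le c^{1/2}$. Lemma 3.1 then applies, with the same $r_0,K,L$, to $A$ and every unitary conjugate of $b$. In particular $U^\varepsilon(A,b)\le U(A,b)+\varepsilon\log K$. Since $K$ does not depend on $\varepsilon$, it suffices to prove
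$$U^\varepsilon(A,b)\ge Y(A,b)-\varepsilon+\varepsilon\log\frac\varepsilon{2c}.\tag{5.4}$$

*Step 1: reduction to a minimum on the unitary orbit.* Let $\mathcal M^{\mathcal U}$ be the tracial ultrapower of $\mathcal M$ along a free ultrafilter $\mathcal U$ on $\mathbb N$. Given unitaries $u_j\in\mathcal M$, let $\tilde b\in\mathcal M^{\mathcal U}$ be the class of $(u_jbu_j^*)$.

The maximizers $(R_j,S_j)$ for $(A,u_jbu_j^*)$ all lie in $\mathcal K$, so they form an admissible pair in $\ell_\infty(\mathcal M)$. The quotient map onto $\mathcal M^{\mathcal U}$ commutes with inverses, logarithms and our norm convergent integrals. Thus the class of $(R_j,S_j)$ satisfies (3.2) for $(A,\tilde b)$, and
$$U^\varepsilon(A,\tilde b)=\lim_{\mathcal U}U^\varepsilon(A,u_jbu_j^*).\tag{5.5}$$

Choose $(u_j)$ to be a minimizing sequence for $u\mapsto U^\varepsilon(A,ubu^*)$. Replace $(\mathcal M,b)$ by $(\mathcal M^{\mathcal U},\tilde b)$. This does not increase the left side of (5.4), and it leaves the right side unchanged.

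Every self-adjoint $V$ in the ultrapower lifts to a bounded self-adjoint sequence $(V_j)$. Applying (5.5) to $(e^{ihV_j}u_j)$, we see that after the replacement
$$U^\varepsilon(A,b_h)\ge U^\varepsilon(A,b),\qquad b_h=e^{ihV}be^{-ihV},$$
for all real $h$ and all self-adjoint $V$.

*Step 2: the first order condition.* Let $(R_h,S_h)\in\mathcal K$ be the maximizer for $(A,b_h)$, and write $(R,S)=(R_0,S_0)$. As $h\to0$, the functions $J^\varepsilon_{A,b_h}$ converge to $J^\varepsilon_{A,b}$ uniformly on $\mathcal K$. Weak compactness, upper semicontinuity and uniqueness of the maximizer imply that $R_h\to R$ weakly in $L_2$. With $\widehat R_h=A^{1/2}R_hA^{1/2}$, we have
$$0\le U^\varepsilon(A,b_h)-U^\varepsilon(A,b)\le(J^\varepsilon_{A,b_h}-J^\varepsilon_{A,b})(R_h,S_h)=\tau\big(\widehat R_h(b^{-1}-b_h^{-1})\big).$$
Divide by $h$ and let $h\to0$ from either side. We get $\tau(\widehat R\,[V,b^{-1}])=0$ for every self-adjoint $V$. Hence $\widehat R$ commutes with $b^{-1}$.

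*Step 3: commutativity.* Define $b'$ by (3.4). Then $\widehat R$ also commutes with $b'^{-1}=A^{-1/2}\omega_{p-1}A^{-1/2}$. This says that
$$AR\,\omega_{p-1}=\omega_{p-1}RA .$$
By (2.2), $A\omega_{p+1}=ASA-AR\,\omega_{p-1}$, and this is therefore self-adjoint. So $A=\omega_p$ commutes with $\omega_{p+1}$.

By Lemma 5.2, the operators $R,S,A,b'$ lie in one abelian algebra. Apply Lemma 5.1 at each character of this algebra, and then take the trace. We obtain
$$U(A,b')=J_{A,b'}(R,S)\ge Y(A,b')\ge Y(A,b).$$
By (3.5), $U^\varepsilon(A,b)=U(A,b')-\varepsilon+\varepsilon\,\tau(\log R)$. Since $R\ge\varepsilon/(2c)$, this proves (5.4). ∎

## 6. Proofs of Theorem 1 and Corollary 3

Propositions 4.1 and 5.3 combine into a statement about increasing sequences that involves no conditional expectations.

**Proposition 6.1.** *Let $1<p<2$ and $\eta>0$. Let $0=A_0\le A_1\le\dots\le A_N$ with $A_n\in\mathcal M_n$. Then there are $0<b_1\le\dots\le b_N$ with $b_n\in\mathcal M_n$ and*
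$$Y(A_N,b_N)\le(1+\eta)\sum_{n=1}^N\tau\big(b_n(A_n-A_{n-1})\big)+\eta .$$

*Proof.* By (2.4), the scalar pair $(\rho^2,0)$ represents a pair of positive scalars $(A_*,b_*)$, with $A_*=\rho^{p-1}\sin(p\pi/2)$. By (3.1), $U(A_*,b_*)$ is a constant multiple of $\rho^p$. Fix $\rho>0$ so small that $U(A_*,b_*)\le\eta/2$.

Divide each segment from $A_*+A_{n-1}$ to $A_*+A_n$ into $\ell$ equal steps. For large $\ell$, Proposition 4.1 applies to every step with
$$\delta=\frac{1+\|A_N\|}{\ell A_*},\qquad\varepsilon=\ell^{-2}.$$
Apply it successively, starting from $b_*$. The resulting operators increase, and those produced during the $n$-th segment lie in $\mathcal M_n$. Let $b_n$ be the last one produced during that segment. Iterating the inequality gives
$$U(A_*+A_N,b_N)\le(1-2k^2\delta^2)^{-N\ell}\Big[\frac\eta2+\frac N\ell+(1+\delta)\sum_n\tau\big(b_n(A_n-A_{n-1})\big)\Big].$$
By Proposition 5.3, the left side is at least $Y(A_N,b_N)$. As $\ell\to\infty$, we have $\delta\to0$ and $(1-2k^2\delta^2)^{-N\ell}\to1$. Any sufficiently large $\ell$ therefore works. ∎

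**Proof of Theorem 1(a).** For $p\ge2$, that is $1<q\le2$, the inequality with constant $q$ is [SZ, Theorem 2]. Let $1<p<2$. By density we may assume that the $a_n$ are bounded. Put $a=\sum_{n\le N}a_n$ and $A_n=\sum_{j\le n}\mathcal E_ja_j$. Proposition 6.1, (1.4) and Young's inequality give
$$Y(A_N,b_N)\le(1+\eta)\,\tau(b_Na)+\eta\le Y\Big(\frac{(1+\eta)a}{\sin^2\theta},\,b_N\Big)+\eta .$$
The terms containing $b_N$ on the two ends cancel. Letting $\eta\to0$ yields $\|A_N\|_q\le\|a\|_q/\sin^2\theta$. ∎

**Proof of Theorem 1(b).** This is the usual duality argument [J]. Let $x\ge0$. Consider the set of self-adjoint $N$-tuples in $L_p$ that have a common positive majorant of norm at most $d_p\|x\|_p$. It is convex, and it is closed by weak compactness.

If $(\mathcal E_nx)_{n\le N}$ were outside this set, the Hahn–Banach theorem would give $a_n\in L_q$, necessarily positive, with
$$\tau\Big(x\sum\mathcal E_na_n\Big)=\sum\tau(a_n\mathcal E_nx)>d_p\|x\|_p\Big\|\sum a_n\Big\|_q .$$
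This contradicts (a). A weak limit as $N\to\infty$ gives a majorant for all $n$.

For general $x$ we use the following standard fact:
$$\begin{gathered}\text{if }\mathcal E_n|x^*|\le a\text{ and }\mathcal E_n|x|\le a'\text{ for all }n,\\ \text{then }\mathcal E_nx=a^{1/2}y_na'^{1/2}\text{ with contractions }y_n\in\mathcal M.\end{gathered}\tag{6.1}$$
Indeed, $\left(\begin{smallmatrix}|x^*|&x\\x^*&|x|\end{smallmatrix}\right)\ge0$ and $\mathcal E_n$ is completely positive, so $\left(\begin{smallmatrix}a&\mathcal E_nx\\ \mathcal E_nx^*&a'\end{smallmatrix}\right)\ge0$. This is equivalent to the factorization. Applying the positive case to $|x^*|$ and $|x|$ completes the proof. ∎

**Proof of (1.3).** For $r\ge4$, use $|\mathcal E_nz_n|^2\le\mathcal E_n|z_n|^2$ and Theorem 1(a) with $q=r/2$. The case $r\le4/3$ follows by duality of the column spaces. ∎

**Sharpness.** For $p\ge2$, the constant $q$ is sharp already for classical martingales on finite probability spaces.

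For $p\le2$ put $r=2q$. As in [JX1], we test on the corner filtration of a matrix algebra. In $M_N(\mathbb C)$ let
$$P_n=e_{11}+\dots+e_{nn},\qquad\mathcal M_n=P_nM_N(\mathbb C)P_n+\mathbb C(1-P_n).$$
Given a matrix $z$, put $z_n=e_{1n}z$. Then $\mathcal E_nz_n=e_{1n}zP_n$, and so
$$\sum|z_n|^2=|z|^2,\qquad\sum|\mathcal E_nz_n|^2=|\mathcal Tz|^2,$$
where $\mathcal Tz=\sum e_{nn}zP_n$ is the lower triangular part of $z$.

Take $z=(\hat h(i-j))_{i,j\le N}$, where $h$ is a trigonometric polynomial. Then $\mathcal Tz$ is the Toeplitz matrix of the Riesz projection $P_+h$. The matrix $z$ has norm at most $\|h\|_\infty$ and differs from the corresponding circulant by a matrix of bounded rank. Hence $\tau(|z|^{2j})\to\int_{\mathbb T}|h|^{2j}$ for each integer $j\ge1$, as $N\to\infty$. By polynomial approximation, $\|z\|_r\to\|h\|_r$. Likewise $\|\mathcal Tz\|_r\to\|P_+h\|_r$.

The norm of $P_+$ on $L_r(\mathbb T)$ is $1/\sin(\pi/r)$ by [HV]. We need only the lower bound, which is due to Gohberg and Krupnik. It shows that (1.3) is sharp for $r\geq4$, and by duality for $r\le4/3$.

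A smaller constant in Theorem 1(a) would improve (1.3), so (a) is sharp. By Hölder's inequality, a smaller constant in either assertion of (b) would improve (a). ∎

## 7. Proof of Theorem 2

Put $g(s)=\Phi^{-1}(s^p)$ and $h_t(s)=st/(s+t)$. Suppose that
$$F\le g\le\mu F,\qquad\text{where}\quad F(s)=cs+\int_0^\infty h_t(s)\,d\nu(t),\tag{7.1}$$
for some $c\ge0$ and some positive measure $\nu$. We first prove the inequality of Theorem 2(b) with this $\mu$.

For positive $y\in L_1$ and $v\in\mathcal M$, completing the square gives
$$h_t(y)\le v^*yv+t(1-v)^*(1-v),$$
with equality for $v=t(t+y)^{-1}$. It follows that $h_t$ preserves order on the positive part of $L_1$. Taking $v=t(t+\mathcal E_ny)^{-1}$ and applying $\mathcal E_n$, we also get $\mathcal E_nh_t(y)\le h_t(\mathcal E_ny)$. Both properties pass to $F$ by integration.

Let $x\ge0$ and put $y=\Phi(x)^{1/p}\in L_p$, so that $x=g(y)$. By Theorem 1(b) there is $b$ with $\mathcal E_ny\le b$ for all $n$ and $\tau(b^p)\le d_p^{\,p}\,\tau\Phi(x)$. Then
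$$\mathcal E_nx\le\mu\,\mathcal E_nF(y)\le\mu F(\mathcal E_ny)\le\mu F(b)\le\mu\,g(b),$$
and $\tau\Phi(g(b))=\tau(b^p)\le d_p^{\,p}\,\tau\Phi(x)$. For general $x$, apply this to $|x^*|$ and $|x|$ and use (6.1). We obtain
$$\tau\big[\Phi({\sup_n}^+\mathcal E_nx/\mu)\big]\le d_p^{\,p}\,\tau\Phi(|x|).$$

**Verification of (7.1).** If $g$ is operator monotone, Löwner's theorem gives (7.1) with $F=g$ and $\mu=1$. This proves (1.2).

If $\Phi^{1/p}$ is convex, then $g$ is concave and increasing with $g(0+)=0$. So $g(s)=cs+\int\min(s,t)\,d\nu(t)$ for some $c\ge0$ and some positive measure $\nu$. Since $h_t(s)\le\min(s,t)\le2h_t(s)$, we get (7.1) with $\mu=2$.

If $\Phi(\lambda t)\le(\kappa\lambda)^p\Phi(t)$ for $\lambda\le1$, then $g(s)\le\kappa(s/r)g(r)$ for $s\ge r$. The concave nondecreasing function
$$\bar g(s)=\inf_{r>0}g(r)(1+\kappa s/r)$$
therefore satisfies $g\le\bar g\le(1+\kappa)g$. Applying the previous case to $\bar g/(1+\kappa)$ gives (7.1) with $\mu=2(1+\kappa)$.

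**Sharpness in (a).** Suppose that $0\le x_n=ay_nb$ with $\sigma=\sup\|y_n\|\le1$. Then $a'=\sigma(aa^*+b^*b)/2$ majorizes every $x_n$, and convexity gives
$$\tau\Phi(a')\le\tfrac\sigma2\big(\tau\Phi(|a|^2)+\tau\Phi(|b|^2)\big).$$
So for a positive sequence, $\tau[\Phi(\sup_n^+x_n)]$ is at least the infimum of $\tau\Phi(a')$ over its majorants.

Now suppose that (1.2) holds with a constant $C$ in all finite-dimensional algebras. The convex functions $\Phi_\lambda(t)=\Phi(\lambda t)/\Phi(\lambda)$ converge to $t^p$ locally uniformly, and $\Phi_\lambda(t)\ge t$ for $t\ge1$. Fix $x\ge0$ in a finite-dimensional algebra and apply the inequality to $\lambda x$. We find majorants $a_\lambda$ of $(\mathcal E_nx)$ with
$$\tau\Phi_\lambda(a_\lambda)\le C\,\tau\Phi_\lambda(x)+1/\lambda .$$
They remain bounded as $\lambda\to\infty$. Any cluster point $a$ is a majorant with $\tau(a^p)\le C\tau(x^p)$. The sharpness in Theorem 1 gives $C\ge d_p^{\,p}$.

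**The examples.** We use an observation of Ando [A]: if $G>0$ is operator monotone on $(0,\infty)$, then so is the inverse function of $tG(t)$. Here is a short proof.

Let $X,Z$ be positive definite matrices with $XG(X)\le ZG(Z)$. Let $\lambda$ be the least number in $[1,\infty)$ with $X\le\lambda Z$. The function $t/G(t)$ is operator monotone, so
$$XG(X)^{-1}\le\lambda ZG(\lambda Z)^{-1}\le\lambda ZG(Z)^{-1}.$$
Monotonicity of the operator geometric mean $\#$ gives $X=(XG(X))\,\#\,(XG(X)^{-1})\le\sqrt\lambda\,Z$. Hence $\lambda=1$, as required.

For $\Phi(t)=t^p\log(1+t^\beta)$ with $0<\beta\le1$, the function $g$ is the inverse of $tG(t)$, where $G(t)=(\log(1+t^\beta))^{1/p}$. This $G$ is a composition of operator monotone functions, so $g$ is operator monotone. Clearly $\Phi(\lambda t)/\Phi(\lambda)\to t^p$. The case $\Phi(t)=t^p$ is immediate. ∎
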